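\documentclass[11pt]{article}
\usepackage[letterpaper, margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{stallings}{Stallings' Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}^3}
\newcommand{\Ax}{\mathcal{A}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}

\title{Concordance implies isotopy for knots of small curvature\\ in hyperbolic 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

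\begin{abstract}
Let $M$ be a closed oriented hyperbolic 3-manifold. We show that two knots in $M$ which have geodesic curvature less than $1$ and represent primitive classes are almost-concordant only if they are isotopic. In fact, Stees' extension of Milnor's invariants determines such a knot up to isotopy, just as the classical invariants determine a pure braid. The same holds for links. The theorem applies to every simple closed geodesic, and to infinitely many knot types in all but finitely many primitive homotopy classes. As a by-product, the Almost-Concordance Conjecture holds for these classes. The proof recovers the knot group from the sphere at infinity of hyperbolic space, one lift of the knot at a time.
\end{abstract}


\section{Introduction}\label{sec:intro}

Concordance is usually far coarser than isotopy, and Milnor's $\ol{\mu}$-invariants \cite{Milnor57} are far coarser than concordance. They vanish on every knot in $S^3$, and a link has vanishing Milnor invariants exactly when it is concordant to a sublink of a homology boundary link \cite{IIKM}. Pure braids are the classical exception. By work of Artin and Stallings \cite{Artin,Stallings}, a pure braid is determined by its Milnor invariants, so concordant pure braids are isotopic; see also \cite{HL}. In this paper we find the same rigidity among \emph{knots}, in every closed hyperbolic 3-manifold.

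Two knots in a closed oriented 3-manifold $M$ are \emph{almost-concordant} if they become topologically concordant in $M\times[0,1]$ after a local knot is tied into one of them. Such knots are freely homotopic, and we write $\wt{\mathcal{C}}^M_x$ for the set of almost-concordance classes in the free homotopy class $x$. If $x$ has a dual 2-sphere, this set is a single point \cite{DNPR,FNOP,Yildiz}. The Almost-Concordance Conjecture of Celoria \cite{Celoria} and Friedl-Nagel-Orson-Powell \cite{FNOP} predicts that, for $M\neq S^3$, it is infinite in all other cases. Previous work on $\wt{\mathcal{C}}^M_x$ has concentrated on this lower bound. It is known, for instance, when:
\begin{itemize}
\item $x$ is trivial, or is a torsion or homologically special class of one of several kinds \cite{Schneiderman,FNOP,NOPP,Yildiz,Kuzbary};
\item $x$ is the fiber of a Seifert fibration \cite{Miller};
\item $M$ is aspherical, $x$ is primitive and of infinite order in $H_1(M)$, its nontrivial powers have cyclic centralizers, and $\pi_1(M)/\langle x\rangle$ has an invariant ordering \cite[Theorem 5.2]{Stees25}.
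\end{itemize}
The last result uses Stees' extension of Milnor's invariants to links in 3-manifolds \cite{Stees23}, which builds on \cite{Miller,Heck}. It shows that these invariants distinguish many knots. We address the opposite question: when do they distinguish \emph{all} knots of a given kind, and so yield a classification?


\subsection{Overview of technique and results}\label{subsec:overview}

From now on $M$ is a closed oriented hyperbolic 3-manifold, of sectional curvature $-1$. A smooth link $L\subset M$ has \emph{small curvature} if its geodesic curvature is everywhere less than $1$, the curvature of a horocycle. We call $L$ \emph{primitive} if no component represents a proper power in $\pi_1(M)$ and no two components are freely homotopic as unoriented curves. Every union of disjoint simple closed geodesics has both properties.

Following Stallings, two links are \emph{$I$-equivalent} if they cobound disjoint, properly embedded topological annuli in $M\times[0,1]$, which are allowed to be wild. Our main theorem, proved in Section~\ref{subsec:proof}, is the following.

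\begin{theorem}\label{thm:main}
Let $L$ and $L'$ be primitive links of small curvature in $M$. The following are equivalent.
\begin{enumerate}[label=(\arabic*)]
\item $L$ and $L'$ are ambient isotopic.
\item $L$ and $L'$ are smoothly concordant.
\item $L$ and $L'$ are topologically almost-concordant.
\item $L$ and $L'$ are $I$-equivalent.
\item All of Milnor's invariants $\ol{\mu}_n(L')$ relative to $L$ are defined and vanish.
\end{enumerate}
\end{theorem}

Thus the classification of these links up to almost-concordance is their classification up to isotopy, and a tower of nilpotent-by-$\pi_1(M)$ quotients of the link group carries all of it. Since the trace of a non-ambient topological isotopy is an $I$-equivalence, such an isotopy between them can also be replaced by an ambient one.

The family covered by Theorem~\ref{thm:main} is large, because nearly parallel strands can be braided at almost no cost in curvature. Recall that a pure braid is \emph{Brunnian} if deleting any one strand makes it trivial. An \emph{$n$-basing}, recalled in Section~\ref{sec:milnor}, expresses that two links have the same Milnor invariants below order $n$.

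\begin{theorem}\label{thm:braids}
Fix $m\geq2$. All but finitely many primitive classes $x\in[S^1,M]$ contain a family of knots $K_\beta$ of small curvature, indexed by the pure braid group $P_m$, such that:
\begin{enumerate}[label=(\arabic*)]
\item If $\beta\neq\beta'$ are Brunnian, then $K_\beta$ and $K_{\beta'}$ are not isotopic.
\item If $\beta$ lies in the $n$th lower central subgroup of $P_m$, then $K_\beta$ admits an $n$-basing relative to $K_1$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:acc}
For all but finitely many primitive classes $x$, the set $\wt{\mathcal{C}}^M_x$ is infinite. Moreover, in each of these classes, no finite number of the invariants in Theorem~\ref{thm:main}(5) suffices to detect isotopy.
\end{corollary}

\noindent No hypothesis on homology or orderability is needed here, so the corollary applies to hyperbolic homology spheres. It does not settle the whole Almost-Concordance Conjecture, and Theorem~\ref{thm:main} says nothing about knots which cannot be isotoped to have small curvature. We return to these limitations in Section~\ref{sec:further}.

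The proof of Theorem~\ref{thm:main} takes place in $\HH$, where $L$ lifts to infinitely many lines. Any finite set of these lines is a trivial tangle in the ball $\HH\cup S^2_\infty$. Its group is free, and is a quotient of the group of the punctured sphere at infinity. We show in Section~\ref{sec:infinity} that Milnor's invariants determine the kernel of this quotient map. Hence $L$ and $L'$ have the same finite subtangles.

The main difficulty is to pass from finite sets of lines to all of them. A loop in the complement of the lifts of $L'$ corresponds to a word in the meridians of each finite subtangle of $L$. These words might grow without bound as lines are added, and then they would define only an element of Higman's unrestricted free product \cite{Higman}. Proposition~\ref{prop:stable} shows that they stabilize. The reason is that a distant line of small curvature can be separated from the loop by a surface equidistant from a plane, and the loop can be pushed to infinity on its own side of that surface. Once the words stabilize we obtain an isomorphism of link groups, and theorems of Waldhausen \cite{Waldhausen} and Gabai-Meyerhoff-Thurston \cite{GMT} convert it into an isotopy.

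Some of the ingredients are familiar. Lifts to covering spaces were used to obstruct concordance in \cite{Miller,FNOP,NOPP}. Controlling a knot through the critical points of height functions goes back to Milnor \cite{Milnor50}. Funar and Gadgil \cite{FG} studied curves with unknotted lifts, and showed that homotopic primitive curves of this kind lift to isotopic curves in a finite cover. Theorem~\ref{thm:main} instead decides when curves of small curvature are isotopic in $M$ itself.


\subsection{Notation}\label{subsec:notation}

We write $M=\HH/G$, so that $G=\pi_1(M)$. Links are nonempty, oriented and ordered. The exterior of $L$ is $E$, its group is $\pi=\pi_1(E)$, and $\Gamma=\ker(\pi\twoheadrightarrow G)$. The lower central series of a group $F$ is $\gamma_1F=F$, $\gamma_{n+1}F=[F,\gamma_nF]$, and we abbreviate $\Gamma_n=\gamma_n\Gamma$. Primes denote the corresponding objects for $L'$. Homotopies are free unless we say otherwise. A \emph{graph} is a finite connected 1-complex. Two maps from a graph to a connected space are homotopic exactly when they induce conjugate homomorphisms on $\pi_1$.


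\section{Milnor's invariants in closed orientable 3-manifolds}\label{sec:milnor}

We need only the algebraic characterization of the invariants of \cite{Stees23}.

\begin{definition}[\cite{Stees23}]\label{def:basing}
An \emph{$n$-basing} for $L'$ relative to $L$ is an isomorphism
\[\phi\colon\pi'/\Gamma'_n\xrightarrow{\ \cong\ }\pi/\Gamma_n\]
with the following two properties. It commutes with the projections to $G$. For suitable basings of the links, it takes the meridian and a longitude of each component $L'_i$ to the meridian and a longitude of $L_i$.
\end{definition}

A 1-basing exists exactly when corresponding components are freely homotopic. If an $n$-basing exists, then $\ol{\mu}_n(L')$ relative to $L$ is defined, and it vanishes if and only if an $(n+1)$-basing exists; see \cite{Stees23} or \cite[Section 2]{Stees25}. Condition (5) of Theorem~\ref{thm:main} therefore says that $L'$ admits an $n$-basing relative to $L$ for every $n$. The $n$-basings are not required to be compatible with one another.

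We also use the following result, together with Magnus' theorem that $\bigcap_n\gamma_nF=1$ for a free group $F$.

\begin{stallings}[\cite{Stallings}]
A map of connected spaces which is an isomorphism on $H_1$ and a surjection on $H_2$ induces isomorphisms on all lower central quotients of the fundamental groups.
\end{stallings}


\section{Geometric properties of links of small curvature}\label{sec:geometry}

Let $L$ be a primitive link of small curvature. Fix $\kappa<1$ bounding its curvature, and fix $R>0$ with $\tanh R>\kappa$. When two links are in play, we choose $\kappa$ and $R$ to work for both.


\subsection{Height functions on the lifts}\label{subsec:height}

A \emph{lift} of $L$ is a component of its preimage in $\HH$. A \emph{height function} is a function $f\colon\HH\to\R$ of one of two types:
\begin{itemize}
\item \emph{radial:} the distance from a point which lies on no lift;
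\item \emph{planar:} the signed distance from a totally geodesic plane.
\end{itemize}

\begin{lemma}\label{lem:convex}
Let $\ell$ be a lift and $f$ a height function.
\begin{enumerate}[label=(\alph*)]
\item If $f$ is radial, then $f|_\ell$ is proper and has exactly one critical point, a nondegenerate minimum.
\item If $f$ is planar and $q$ is a critical point of $f|_\ell$ with $f(q)\geq R$, then $q$ is a nondegenerate minimum, and $f|_\ell$ increases strictly in both directions away from $q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $u=\cosh f$ in the radial case and $u=\sinh f$ in the planar case. In the hyperboloid model $u$ is the restriction of a linear function, so its Hessian is $u$ times the metric. Along a unit speed parametrization of $\ell$ we therefore have
\[u''\geq u-\kappa\,|\nabla u|.\]
In the radial case the right side is $\cosh f-\kappa\sinh f\geq1-\kappa$, which gives (a). In the planar case it is $\sinh f-\kappa\cosh f$, which is positive wherever $f\geq R$. Starting from $q$, the function $u$ therefore increases in both directions, stays in the region $f\geq R$, and remains strictly convex. This gives (b).
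\end{proof}

In particular each lift is a properly embedded line. It is invariant under a nontrivial element of $G$, so it lies within a bounded distance of the axis of that element and has the same two endpoints in $S^2_\infty$. Let $\Ax$ be the set of axes which arise in this way. It is infinite and $G$-invariant.

Since $G$ is discrete and torsion-free, the stabilizer of an axis is infinite cyclic and preserves its direction, and distinct axes have no common endpoint. Since $L$ is primitive, each $\alpha\in\Ax$ belongs to exactly one lift $\ell_\alpha$, and the stabilizer of $\alpha$ is generated by the class of a longitude. We orient $\alpha$ like $\ell_\alpha$. A compact subset of $\HH$ meets only finitely many lifts.


\subsection{Finite sets of lifts}\label{subsec:finite}

For $A\subset\Ax$ put
\[\ell_A=\bigcup_{\alpha\in A}\ell_\alpha,\qquad X_A=\HH-\ell_A,\qquad F_A=\pi_1(X_A),\qquad X=X_\Ax.\]
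Then $\pi_1(X)=\Gamma$. Write $\mu_\alpha$ for a meridian of $\ell_\alpha$. By Alexander duality, the $\mu_\alpha$ with $\alpha\in A$ form a basis of $H_1(X_A)$. By general position, $F_A$ is the quotient of $\Gamma$ by the normal closure of the $\mu_\alpha$ with $\alpha\notin A$.

From here on, $A$ and $B$ denote \emph{finite nonempty} subsets of $\Ax$. Let $\Sigma_A$ be the sphere $S^2_\infty$ with the $2|A|$ endpoints of the axes in $A$ removed, and put
\[\ol{X}_A=X_A\cup\Sigma_A.\]
This is an open subset of the closed ball $\HH\cup S^2_\infty$. Hence it is a manifold with boundary $\Sigma_A$, homotopy equivalent to its interior $X_A$. Let $i_A\colon\Sigma_A\hookrightarrow\ol{X}_A$ be the inclusion.

For a radial function $f$ put $\Omega_f=S^2_\infty$. For a planar function $f$, let $\Omega_f\subset S^2_\infty$ be the open disk at infinity on the positive side of the plane. Call $(f,t)$ \emph{admissible for $A$} if $t>0$ is a regular value of $f|_{\ell_A}$ and, in the planar case, $t\geq R$ and no endpoint of an axis in $A$ lies on the circle $\partial\Omega_f$. By Lemma~\ref{lem:convex}, $f|_{\ell_A}$ has only finitely many critical values in the relevant range.

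\begin{lemma}\label{lem:sweep}
Let $(f,t)$ be admissible for $A$.
\begin{enumerate}[label=(\alph*)]
\item Up to homotopy, $X_A$ is obtained from the connected set $X_A\cap\{f\leq t\}$ by attaching one 1-cell for each critical point of $f|_{\ell_A}$ above level $t$. In particular, $\pi_1(X_A\cap\{f\leq t\})$ is a free factor of $F_A$.
\item Every map from a graph to $X_A\cap\{f\geq t\}$ is homotopic in $\ol{X}_A$ to a map into $\Sigma_A\cap\Omega_f$.
\end{enumerate}
\end{lemma}

\begin{proof}
The gradient lines of $f$ identify $\{f>0\}\cup\Omega_f$ with $\Omega_f\times(0,\infty]$. Along each end of each line in $\ell_A$, the function $f$ tends to $+\infty$ or $-\infty$, according to whether or not the endpoint lies in $\Omega_f$.

Choose disjoint closed round disks $\Delta_e\subset\Omega_f$ about the endpoints $e$ that lie in $\Omega_f$. For all large $T$, the set $\ell_A\cap\{f\geq T\}$ consists of one ray for each $e$. The function $f$ has no critical point on this ray, and the ray lies in $\operatorname{int}\Delta_e\times[T,\infty)$. So $X_A$ is a product above level $T$.

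Between the levels $t$ and $T$, the set $\ell_A$ is a compact tangle in $\Omega_f\times[t,T]$. By Lemma~\ref{lem:convex}, all critical points of the height function on this tangle are nondegenerate minima. The complement of such a tangle is built from its bottom level by attaching one 1-handle for each minimum; see \cite[Section 6.2]{GS}. This proves (a).

Turned upside down, the same complement is built from its top level by attaching 2-handles. Take $T$ larger than the values of $f$ on the given graph. We can then homotope the graph into $X_A\cap\{f=T\}$. Each disk $\Delta_e\times\{T\}$ contains exactly one point of $\ell_A$, and there are no others at this level, so we can homotope the graph off the interiors of these disks. It now slides along gradient lines to $\Omega_f$ without meeting $\ell_A$. This proves (b).
\end{proof}

Fix a point $o\in\HH$ on no lift. Let $D_r$ be the closed ball of radius $r$ about $o$, and let $A(r)$ be the finite set of $\alpha\in\Ax$ such that $\ell_\alpha$ meets $D_r$. We only use radii $r$ for which $A(r)$ is nonempty and $\partial D_r$ is transverse to the lifts.

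\begin{corollary}\label{cor:free}
\begin{enumerate}[label=(\alph*)]
\item The space $\ol{X}_A$ is homotopy equivalent to a wedge of $|A|$ circles, and $i_A$ is surjective on $\pi_1$. For $\alpha\in A$, a small circle in $\Sigma_A$ about either endpoint of $\alpha$ is homotopic to $\mu_\alpha^{\pm1}$, with sign determined by the orientation of $\alpha$.
\item The inclusion $D_r\cap X\hookrightarrow X_{A(r)}$ is a homotopy equivalence.
\item The group $\Gamma$ is free of countably infinite rank.
\item If two maps from a graph to $X$ are homotopic in $X_A$ for every $A$, then they are homotopic in $X$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (a), apply Lemma~\ref{lem:sweep} to the distance from $o$, with $t$ so small that $\{f\leq t\}$ misses $\ell_A$. Use part (b) of the lemma on a graph carrying all of $F_A$. The statement about circles follows from the description of the rays in the proof.

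For (b), each line of $\ell_{A(r)}$ has its only critical point inside $D_r$, so no 1-cells are attached. For (c), Lemma~\ref{lem:sweep}(a) shows that $\Gamma$ is the union of the free groups $\pi_1(D_r\cap X)$, each of which is obtained from the earlier ones by adding free generators. For (d), both maps have image in some $D_r$, and we apply (b).
\end{proof}


\section{Comparing links at infinity}\label{sec:infinity}

Let $L$ and $L'$ be primitive links of small curvature whose corresponding components are freely homotopic. They have the same set $\Ax$ of oriented axes, and hence the same punctured spheres $\Sigma_A$. We choose the point $o$ on no lift of either link.

\begin{definition}\label{def:agree}
The links $L$ and $L'$ \emph{agree at infinity} if, for every $A$, a loop in $\Sigma_A$ is nullhomotopic in $\ol{X}_A$ exactly when it is nullhomotopic in $\ol{X}'_A$.
\end{definition}

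Given a loop $c$ in $\Sigma_A$, let $c_T$ be its radial projection to $\partial D_T$. The closure of a bounded neighborhood of an axis meets $S^2_\infty$ only in the endpoints of the axis. Therefore
\begin{equation}\label{eq:far}
d\Big(c_T,\ \bigcup_{\alpha\in A}\alpha\Big)\longrightarrow\infty\qquad\text{as }T\to\infty.
\end{equation}
In particular, for large $T$ the loop $c_T$ is homotopic to $c$ in both $\ol{X}_A$ and $\ol{X}'_A$. The groups $F_A$ and $F'_A$ are free. By Magnus' theorem, agreement at infinity follows once we know, for all $A$, $c$ and $n$, that
\begin{equation}\label{eq:goal}
[c]\in\gamma_nF_A\iff[c]\in\gamma_nF'_A.
\end{equation}


\subsection{$I$-equivalence}

\begin{proposition}\label{prop:Iequiv}
If $L$ and $L'$ are $I$-equivalent, then they agree at infinity.
\end{proposition}

\begin{proof}
The annuli lift to closed strips $S_\alpha\cong\R\times[0,1]$ in $\HH\times[0,1]$, one for each $\alpha\in\Ax$. The strip $S_\alpha$ joins $\ell_\alpha\times\{0\}$ to $\ell'_\alpha\times\{1\}$. The stabilizer of $\alpha$ acts cocompactly on it, so it lies within a bounded distance of $\alpha\times[0,1]$.

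Let $W$ be the complement of the strips $S_\alpha$ with $\alpha\in A$. It is an oriented 4-manifold with boundary $X_A\sqcup X'_A$. By Lefschetz duality, $H_k(W,X_A)\cong H^{4-k}_c(W-X'_A)$. The space $W-X'_A$ is the complement in $\HH\times[0,1)$ of a closed set homeomorphic to a finite disjoint union of copies of $\R\times[0,1)$. Both this closed set and $\HH\times[0,1)$ have vanishing compactly supported cohomology. Hence $H_*(W,X_A)=0$, and likewise $H_*(W,X'_A)=0$.

By Stallings' Theorem, $F_A$ and $F'_A$ both map to $\pi_1(W)$ by isomorphisms on all lower central quotients. By \eqref{eq:far}, the annulus $c_T\times[0,1]$ lies in $W$ for large $T$. This proves \eqref{eq:goal}.
\end{proof}


\subsection{Milnor's invariants}

An $n$-basing is a purely algebraic object. Because the link groups are finitely generated, however, it can be realized by a map which moves points of $\HH$ a bounded distance. Such a map cannot be seen from infinity.

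\begin{proposition}\label{prop:milnor}
If $L'$ admits an $n$-basing relative to $L$ for every $n$, then $L$ and $L'$ agree at infinity.
\end{proposition}

\begin{proof}
Fix $n$ and an $n$-basing $\phi$. We first show that $\phi$ takes the $\Gamma'$-conjugacy class of $\mu'_\alpha$ to the $\Gamma$-conjugacy class of $\mu_\alpha$, modulo the $n$th lower central subgroups. A based meridian encircles the lift whose stabilizer is generated by the image in $G$ of the corresponding based longitude. Since $\phi$ commutes with the projections to $G$, Definition~\ref{def:basing} gives the claim for one $\alpha$ in each $G$-orbit. Conjugating by elements of $\pi'$ gives it for all $\alpha$. It follows that $\phi$ induces an isomorphism
\[\phi_A\colon F'_A/\gamma_nF'_A\longrightarrow F_A/\gamma_nF_A.\]

Let $Z$ be the 1-skeleton of a triangulation of $E'$. Choose a based map $h\colon Z\to E$ such that the induced homomorphism $\pi_1(Z)\to\pi/\Gamma_n$ is the composite of $\pi_1(Z)\to\pi'/\Gamma'_n$ with $\phi$. The maps $h$ and $Z\hookrightarrow M$ induce the same homomorphism to $G$. Hence $h$ lifts to a $G$-equivariant map $\wt{h}\colon\wt{Z}\to X$, where $\wt{Z}\subset X'$ is the preimage of $Z$. Since $Z$ is compact, $\wt{h}$ moves points a bounded distance. For every loop $w$ in $\wt{Z}$, the isomorphism $\phi_A$ takes the conjugacy class of $w$ to that of $\wt{h}\circ w$.

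Now let $c$ be a loop in $\Sigma_A$. Perturb $c_T$ off all lifts of $L'$, push it into the preimage of $E'$, and then push it into $\wt{Z}$. Call the resulting loop $w$. As parametrized loops, both $w$ and $\wt{h}\circ w$ lie within a distance of $c_T$ that is bounded independently of $T$. By \eqref{eq:far}, for large $T$ the geodesic homotopies from $c_T$ to these two loops miss $\ell_A\cup\ell'_A$. Thus $w$ is homotopic to $c$ in $\ol{X}'_A$, and $\wt{h}\circ w$ is homotopic to $c$ in $\ol{X}_A$. So $\phi_A$ takes the conjugacy class of $c$ to the conjugacy class of $c$, which proves \eqref{eq:goal}.
\end{proof}


\subsection{The comparison maps}

Suppose $L$ and $L'$ agree at infinity. By Corollary~\ref{cor:free}(a), the spaces $\ol{X}_A$ and $\ol{X}'_A$ are aspherical, and their fundamental groups are the same quotient of $\pi_1(\Sigma_A)$. Hence there is a homotopy equivalence
\[\theta_A\colon\ol{X}'_A\longrightarrow\ol{X}_A\qquad\text{with}\qquad\theta_A\circ i'_A\simeq i_A.\]
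Since $i'_A$ is surjective on $\pi_1$, a map from $\ol{X}'_A$ to an aspherical space is determined up to homotopy by its restriction to $\Sigma_A$. So $\theta_A$ is unique up to homotopy, and it has the following properties.
\begin{enumerate}[label=(N\arabic*)]
\item For $A\subset B$, the maps $\theta_A$ and $\theta_B$ commute up to homotopy with the inclusions $\ol{X}'_B\subset\ol{X}'_A$ and $\ol{X}_B\subset\ol{X}_A$.
\item For $g\in G$, we have $g\circ\theta_A\simeq\theta_{gA}\circ g$.
\item For every $\alpha\in\Ax$, we have $\theta_A\circ\mu'_\alpha\simeq\mu_\alpha$ in $\ol{X}_A$.
\end{enumerate}
For (N3), use Corollary~\ref{cor:free}(a) if $\alpha\in A$. If $\alpha\notin A$, both loops are nullhomotopic.


\section{Proofs of main results}\label{sec:main}

\subsection{Stabilization}\label{subsec:stable}

The next proposition is the heart of the paper.

\begin{proposition}\label{prop:stable}
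Suppose $L$ and $L'$ agree at infinity. For every map $w\colon Y\to X'$ from a graph, there is a map $v\colon Y\to X$ such that $v\simeq\theta_A\circ w$ in $\ol{X}_A$ for every $A$. It is unique up to homotopy in $X$.
\end{proposition}

\begin{proof}
Uniqueness is Corollary~\ref{cor:free}(d). For existence, choose $r_0$ with $w(Y)\subset D_{r_0}$, and choose $r\geq r_0+2R$. By Corollary~\ref{cor:free}(b), there is a map
\[v\colon Y\to D_r\cap X\qquad\text{with}\qquad v\simeq\theta_{A(r)}\circ w\ \text{ in }\ol{X}_{A(r)}.\]
We show that this $v$ works for every $A$. By (N1) it is enough to treat sets containing $A(r)$, and we add one axis at a time. Suppose then that $A\supset A(r)$ and $v\simeq\theta_A\circ w$ in $\ol{X}_A$. Let $B=A\cup\{\alpha\}$ with $\alpha\notin A$.

\smallskip
\emph{Step 1: separating the new line from $D_r$.}
Let $q$ be the point of $\ell_\alpha$ closest to $o$, and put $\rho=d(o,q)$. Since $\alpha\notin A(r)$, we have $\rho>r$. For $s>0$, let $\Pi_s$ be the plane orthogonal to the ray from $o$ through $q$ at distance $s$ from $o$. Choose
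\[r-R<s<\rho-R\]
so that no endpoint of an axis in $B$ lies on the circle at infinity of $\Pi_s$. This excludes only finitely many values of $s$. Let $f$ be the signed distance from $\Pi_s$, with $f(o)=-s$. Choose a regular value $t$ of $f|_{\ell_B}$ with $R\leq t<\rho-s$, and put
\[U=\{f\leq t\}.\]
Since $f$ is 1-Lipschitz, $f\leq r-s<R$ on $D_r$. Thus $D_r\subset U$.

The line $\ell_\alpha$ is orthogonal at $q$ to the ray, and the ray is a gradient line of $f$. So $q$ is a critical point of $f|_{\ell_\alpha}$, with value $\rho-s>t\geq R$. By Lemma~\ref{lem:convex}(b), it is the global minimum. Hence $\ell_\alpha$ misses $U$, and
\begin{equation}\label{eq:U}
U\cap X_B=U\cap X_A.
\end{equation}

\emph{Step 2: moving $\theta_B\circ w$ into $U$.}
On $w(Y)$ we have $-f\geq s-r_0>R$. Choose a regular value $t'$ of $-f|_{\ell'_B}$ with $R\leq t'<s-r_0$. Apply Lemma~\ref{lem:sweep}(b) to the link $L'$ and the admissible pair $(-f,t')$. It gives a map
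\[c\colon Y\to\Sigma_B\cap\Omega_{-f}\qquad\text{with}\qquad w\simeq i'_B\circ c\ \text{ in }\ol{X}'_B.\]
By the definition of $\theta_B$, we have $\theta_B\circ w\simeq i_B\circ c$. Now $\Omega_{-f}$ is the open disk at infinity of the half-space $\{f<0\}\subset U$. Pushing $c$ slightly into $\HH$ therefore gives a map
\[u\colon Y\to U\cap X_B\qquad\text{with}\qquad u\simeq\theta_B\circ w\ \text{ in }\ol{X}_B.\]

\emph{Step 3: comparing $u$ with $v$.}
By (N1) and the inductive hypothesis, $u\simeq\theta_A\circ w\simeq v$ in $\ol{X}_A$. Both $u$ and $v$ map into $U\cap X_A$. By Lemma~\ref{lem:sweep}(a), $\pi_1(U\cap X_A)$ is a free factor of $F_A$, and hence a retract. Two homomorphisms into a retract which are conjugate in the whole group are conjugate in the retract, as one sees by applying the retraction to the conjugating element. Thus $u\simeq v$ in $U\cap X_A$.

By \eqref{eq:U}, this homotopy lies in $X_B$. Hence $v\simeq u\simeq\theta_B\circ w$ in $\ol{X}_B$, which completes the induction.
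\end{proof}


\subsection{From the sphere at infinity to an isotopy}\label{subsec:proof}

\begin{proposition}\label{prop:group}
If $L$ and $L'$ agree at infinity, there is an isomorphism $\Psi\colon\pi'\to\pi$ which commutes with the projections to $G$ and takes each $\mu'_\alpha$ to a conjugate of $\mu_\alpha$.
\end{proposition}

\begin{proof}
Write $\Theta(w)$ for the homotopy class of the map $v$ in Proposition~\ref{prop:stable}. By uniqueness, $\Theta$ is compatible with precomposition by maps of graphs. By uniqueness together with (N2) and (N3),
\begin{equation}\label{eq:equivariant}
\Theta(g\circ w)=g\circ\Theta(w)\quad(g\in G),\qquad\Theta(\mu'_\alpha)=\mu_\alpha.
\end{equation}
Exchanging $L$ and $L'$ replaces each $\theta_A$ by a homotopy inverse, and so gives an inverse to $\Theta$.

Choose a basis of the free group $\Gamma'$, and let $H_k$ be generated by its first $k$ elements. Applying $\Theta$ to a wedge of circles representing $H_k$ gives a homomorphism $\psi_k\colon H_k\to\Gamma$, well defined up to conjugation. The restriction of $\psi_{k+1}$ to $H_k$ is conjugate to $\psi_k$. After conjugating successively, we may assume that $\psi_{k+1}$ extends $\psi_k$. We obtain a homomorphism $\psi\colon\Gamma'\to\Gamma$ which induces $\Theta$ on every map from a graph. In the same way we obtain $\psi'\colon\Gamma\to\Gamma'$ inducing $\Theta^{-1}$.

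We use the following observation twice. Suppose two homomorphisms from $\Gamma'$ to a free group are conjugate on each $H_k$, and one of them is injective. Then they are conjugate on $\Gamma'$. Indeed, a nonabelian subgroup of a free group has trivial centralizer, so for $k\geq2$ the conjugating element is unique, and hence independent of $k$. The same holds with $\Gamma$ in place of $\Gamma'$.

First, the observation shows that $\psi'\psi$ and $\psi\psi'$ are inner. So $\psi$ is an isomorphism. Second, together with \eqref{eq:equivariant} it shows that $\psi$ intertwines the outer actions $G\to\Out(\Gamma')$ and $G\to\Out(\Gamma)$ given by deck transformations.

Since $\Gamma$ has trivial center, conjugation and projection identify $\pi$ with the fiber product $\Aut(\Gamma)\times_{\Out(\Gamma)}G$. The same holds for $\pi'$. Hence $\psi$ extends to an isomorphism $\Psi\colon\pi'\to\pi$ over $G$. The statement about meridians is the second part of \eqref{eq:equivariant}.
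\end{proof}

We recall the two theorems which finish the proof. Waldhausen's theorem \cite[Corollary 6.5]{Waldhausen} applies to compact orientable irreducible 3-manifolds with nonempty incompressible boundary which are not $I$-bundles. It says that an isomorphism between their fundamental groups which respects the peripheral subgroups is induced by a homeomorphism. The theorem of Gabai-Meyerhoff-Thurston \cite[Theorem 0.1(ii)]{GMT} says that homotopic homeomorphisms of a closed hyperbolic 3-manifold are isotopic.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The implications (1)$\Rightarrow$(2)$\Rightarrow$(3) and (1)$\Rightarrow$(5) are immediate. A local knot can be removed by coning, so (3)$\Rightarrow$(4). Each of (4) and (5) implies that corresponding components are freely homotopic. By Propositions~\ref{prop:Iequiv} and~\ref{prop:milnor}, each therefore implies that $L$ and $L'$ agree at infinity. It remains to show that links which agree at infinity are isotopic. Let $\Psi$ be as in Proposition~\ref{prop:group}.

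Let $\lambda_\alpha$ be a longitude commuting with the based meridian $\mu_\alpha$. We claim that the peripheral subgroup $\langle\mu_\alpha,\lambda_\alpha\rangle$ is the centralizer of $\mu_\alpha$ in $\pi$. Suppose $y\in\pi$ commutes with $\mu_\alpha$. The group $G$ permutes the basis of meridians of $H_1(\Gamma)$ as it permutes $\Ax$, so the image of $y$ in $G$ fixes $\alpha$. The stabilizer of $\alpha$ is generated by the image of $\lambda_\alpha$. Hence $y=\lambda_\alpha^kz$, where $z\in\Gamma$ commutes with $\mu_\alpha$. Since $\Gamma$ is free and $\mu_\alpha$ is a basis element of $H_1(\Gamma)$, the element $z$ is a power of $\mu_\alpha$. This proves the claim. The same claim holds for $L'$, so $\Psi$ takes peripheral subgroups to peripheral subgroups.

The exterior $E$ is irreducible, because $M$ is irreducible and no component of $L$ lies in a ball. Its boundary is incompressible, because $\lambda_\alpha$ has infinite order in $G$ and $\mu_\alpha$ has infinite order in $\Gamma$. It is not an $I$-bundle over a torus or Klein bottle, because $\pi$ surjects onto $G$. The same is true of $E'$. By Waldhausen's theorem, $\Psi$ is induced by a homeomorphism $E'\to E$.

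This homeomorphism takes meridians to meridians, so it extends to a homeomorphism $h\colon M\to M$ with $h(L')=L$. Since $\Psi$ lies over the identity of $G$ and $M$ is aspherical, $h$ is homotopic to the identity. It is therefore isotopic to the identity, by Gabai-Meyerhoff-Thurston. Finally, $h(L'_i)$ is homotopic to $L_i$. The link $L$ is primitive, and no nontrivial element of $G$ is conjugate to its inverse. So $h(L'_i)=L_i$ as oriented knots.
\end{proof}


\subsection{Examples: inserting braids}\label{subsec:examples}

We first recall some facts about a pure braid $\beta\in P_m$, drawn in a box $D^2\times I$. The group $\Phi$ of its complement is free on the bottom meridians $x_1,\dots,x_m$. Let $\lambda_i(\beta)\in\Phi$ be the $i$th longitude, closed up along the boundary of the box and normalized so that $x_i$ has exponent sum zero. The $i$th top meridian is the conjugate of $x_i$ by $\lambda_i(\beta)$. By Artin's theorem \cite{Artin}, $\beta$ is trivial if all $\lambda_i(\beta)$ are trivial. If $\beta\in\gamma_nP_m$, then $\beta$ acts trivially on $\Phi/\gamma_{n+1}\Phi$ \cite{Andreadakis}; equivalently, all $\lambda_i(\beta)$ lie in $\gamma_n\Phi$.

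\begin{proof}[Proof of Theorem~\ref{thm:braids}]
\emph{Construction.}
Fix a small $\delta>0$, and cover the unit tangent bundle of $M$ by $N$ balls of radius $\delta$. Let $\sigma$ be the unit speed closed geodesic in the primitive class $x$. For all but finitely many $x$, its length is at least $10mN$. Among the vectors $\dot\sigma(10j)$ with $0\leq j<mN$, some $m$ lie in the same ball. Let $s_1,\dots,s_m$ be the corresponding times.

The segments $\sigma|_{[s_j-2,s_j+2]}$ lift to segments in $\HH$ which are $O(\delta)$-close to one another in the $C^2$ topology. These lie on $m$ distinct axes, since $x$ is primitive and the times $s_j$ are at least $10$ apart on the circle. Using a cutoff function, deform $\sigma$ on these segments so that their middle halves all run along one geodesic segment. If $\delta$ is small enough, independently of $x$, the resulting immersed curve has curvature less than $1/2$.

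Choose a short subsegment $I$ of the common segment that is embedded in $M$. By general position, we may assume that the curve meets $I$ only in its $m$ coincident strands. For small $\varepsilon$, the box $Q=D^2_\varepsilon\times I$, in Fermi coordinates about $I$, is embedded and meets no other part of the curve. Choose distinct points $z_1,\dots,z_m$ in the open unit disk, and move the strands apart to $\{\varepsilon z_j\}\times I$. A further $C^2$-small perturbation outside $Q$ gives an embedded knot $K_1$ of small curvature.

Fix a smooth function $\chi\colon I\to[0,1]$ which equals $1$ near the ends and $0$ on the middle third. Represent $\beta$ by smooth paths $b_j$ in the open unit disk, with $b_j=z_j$ outside the middle third of $I$. Define $K_\beta$ by replacing the strands in $Q$ with the graphs of
\[s\longmapsto\varepsilon\big(\chi(s)+\eta(1-\chi(s))\big)\,b_j(s),\qquad 0<\eta\leq1.\]
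These functions have $C^2$ norm at most $\varepsilon(C+\eta C_\beta)$, where $C$ depends only on $\chi$. So we may choose $\varepsilon$ once and for all, and then $\eta$ depending on $\beta$, to give $K_\beta$ small curvature. It represents $x$.

\smallskip
\emph{Proof of (2).}
By van Kampen's theorem, the group of $K_\beta$ is the pushout of $\Phi$ and the group of the part of the exterior outside $Q$, over the group of the punctured sphere in $\partial Q$. If $\beta\in\gamma_nP_m$, then the map from the punctured sphere group to $\Phi/\gamma_n\Phi$ is the same as for the trivial braid. So are the longitudes of the strands. Since $\Phi$ maps into $\Gamma$, we obtain an isomorphism between the groups $\pi/\Gamma_n$ of $K_\beta$ and $K_1$. It lies over $G$ and preserves the meridian and longitude, so it is an $n$-basing.

\smallskip
\emph{Proof of (1).}
Let $\wt{Q}\subset\HH$ be a lift of $Q$, and let $A=\{\alpha_1,\dots,\alpha_m\}$ consist of the axes of the lines through it. An element of $G$ which preserves $A$ has a power fixing two distinct axes, and so it is trivial. Hence every other lift of $Q$ meets only a proper subset of the lines in $\ell_A$. For a Brunnian braid, those strands can be straightened inside their box. These straightenings move points a bounded distance, so together they give a homeomorphism which extends by the identity to $S^2_\infty$. We may therefore assume that the tangles $\ell_A$ and $\ell'_A$ of $K_\beta$ and $K_{\beta'}$ differ only by the insertion of $\tau=\beta^{-1}\beta'$ in a single box inside $\wt{Q}$.

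Suppose the two knots are isotopic. Then they agree at infinity by Proposition~\ref{prop:Iequiv}. Let $\theta\colon F'_A\to F_A$ be the isomorphism commuting with the maps from $\pi_1(\Sigma_A)$. We show by induction on $k$ that all $\lambda_i(\tau)$ lie in $\gamma_k\Phi$, the case $k=1$ being vacuous. This implies $\tau=1$.

Let $a_i,a_i^*\in\pi_1(\Sigma_A)$ be based meridians at the two endpoints of $\alpha_i$. Let $\Lambda_i\in F_A$ be a parallel of $\ell_{\alpha_i}$, closed up using the two basing paths, and define $\Lambda'_i\in F'_A$ in the same way. Both $\Lambda_i$ and $\theta(\Lambda'_i)$ conjugate $a_i$ to $a_i^*$. The centralizer of $a_i$ in the free group $F_A$ is $\langle a_i\rangle$, so
\begin{equation}\label{eq:long}
\theta(\Lambda'_i)\in\langle a_i\rangle\Lambda_i.
\end{equation}

Assume that all $\lambda_i(\tau)$ lie in $\gamma_k\Phi$. Then $\tau$ acts trivially on $\Phi/\gamma_{k+1}\Phi$. As in the proof of (2), van Kampen's theorem gives an isomorphism $F'_A/\gamma_{k+1}F'_A\to F_A/\gamma_{k+1}F_A$ which is the identity on loops outside the box. It commutes with the surjections from $\pi_1(\Sigma_A)$, so it is the one induced by $\theta$. Up to a power of $a_i$, it takes $\Lambda'_i$ to the product of $\Lambda_i$ with the image of $\lambda_i(\tau)$, which is central in this quotient.

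By \eqref{eq:long}, the image of $\lambda_i(\tau)$ in $F_A/\gamma_{k+1}F_A$ is thus a power of $a_i$. The exponent is zero, by our normalization of $\lambda_i$. The homomorphism $\Phi\to F_A$ is a map of free groups which is an isomorphism on $H_1$. By Stallings' Theorem it is an isomorphism on lower central quotients. Hence $\lambda_i(\tau)\in\gamma_{k+1}\Phi$, which completes the induction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:acc}]
Take $m=3$. The standard generators $A_{13}$ and $A_{23}$ of $P_3$ generate a free group of rank two, and every element of its commutator subgroup is Brunnian. So there are infinitely many Brunnian braids, and every $\gamma_nP_3$ contains a nontrivial one. By Theorem~\ref{thm:braids}(1) and Theorem~\ref{thm:main}, the corresponding knots are pairwise not almost-concordant. By Theorem~\ref{thm:braids}(2), for each $n$ one of them admits an $n$-basing relative to $K_1$ without being isotopic to $K_1$.
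\end{proof}


\section{Further questions}\label{sec:further}

We close with three directions in which our argument stops short.

\subsection*{Replacing curvature by an algebraic condition}

Some hypothesis is needed in Theorem~\ref{thm:main}, since tying a local slice knot into $K$ does not change its concordance class. Small curvature implies that $\Gamma$ is free, and it is natural to ask whether the theorem holds whenever $\Gamma$ and $\Gamma'$ are free, or merely residually nilpotent. Our proof of Proposition~\ref{prop:stable} does not extend to that setting. It needs Lemma~\ref{lem:sweep} for all planes with one constant $R$.

\subsection*{Proper powers}

If a component represents a proper power, or two components are homotopic, then several lifts share their endpoints. Near those endpoints the lifts may braid periodically, and the sphere at infinity no longer records all of their meridians. Extending Theorem~\ref{thm:main} to this case would require comparing closed braids in a solid torus through their nilpotent quotients.

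\subsection*{Short classes}

Theorem~\ref{thm:main} applies to every primitive class, but Theorem~\ref{thm:braids} omits finitely many of them. We do not know which of these short classes contain infinitely many knot types of small curvature.


\end{document}
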